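\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\MA}{\mathcal A}
\newcommand{\MD}{\mathcal D}
\newcommand{\MH}{\mathcal H}
\newcommand{\MO}{\mathcal O}
\newcommand{\HH}{\mathsf H}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\db}[1]{[\![#1]\!]}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wind}{wind}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

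\title{Many-body edge spectrum along curved interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider interacting lattice fermions whose bulk ground state is gapped and stable, with nonzero Hall conductance, integer or not. For any smooth shape and any short-range boundary interaction, we prove that the low-lying levels of a large sample lie, one by one, below those of a chiral boson. Wen's counting $1,1,2,3,5,7,\dots$ is therefore a universal lower bound on the number of edge levels below a given energy. We also prove a Cardy-type lower bound on the edge entropy, and show that an interface between distinct Hall insulators that both occupy arbitrarily large balls has excitation spectrum $[0,\infty)$.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
A material with a bulk gap and a nonzero Hall conductance has low-energy excitations along its boundary. For independent electrons this is understood in very general geometries. Drouot and Zhu \cite{DZ23} showed that an interface between insulators with different Chern numbers has spectrum throughout the bulk gap, provided that each insulator occupies arbitrarily large balls. They also estimated how densely the gap is filled in a finite sample.

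We ask the same two questions for interacting electrons. There is then no one-particle spectrum, and one must study the many-body Hamiltonian above its ground state. Wen \cite{W90} made a precise prediction for it. In the simplest Hall liquids, integer or fractional, the excitations at fixed particle number should be those of a chiral boson running around the sample. If a round trip takes time $\mathcal T$, the excitation energies are $2\pi n/\mathcal T$, with multiplicity the number $p(n)$ of partitions of $n$. In units of $2\pi/\mathcal T$ they form the sequence
\begin{equation}\label{eq:lambda}
(\lambda_j)_{j\ge0}=(0,\ 1,\ 2,2,\ 3,3,3,\ 4,4,4,4,4,\ 5,\dots).
\end{equation}

A general edge can have more levels than this, because it may carry neutral modes, counterpropagating modes or localized states. The most that can hold universally is an inequality. Our main result, Theorem \ref{thm:count}, is this inequality:
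\[
E_j-E_0\le \frac{2\pi}{\mathcal T}\big(\lambda_j+o(1)\big)\qquad\text{for every } j,
\]
as the sample grows. The time $\mathcal T$ is proportional to the size of the sample, and is determined by a sum rule and the Hall conductance. Apart from locality and charge conservation, the hypotheses on the Hamiltonian concern the bulk only. The edge may be curved, disordered and strongly interacting.

Two further results complete the picture. Theorem \ref{thm:fill} is the many-body version of the main theorem of \cite{DZ23}: under the same geometric condition, the excitation spectrum has no gap at any energy. Theorem \ref{thm:cardy} shows that a sample of size $L$ has at least $e^{c\sqrt{EL}}$ levels below excitation energy $E$, up to energies proportional to $L$.

\subsection{Interacting insulators and interface Hamiltonians}\label{sec:setup}
Let $\MA$ be the CAR algebra over $\ell^2(\ZZ^2,\CC^d)$. For $S\subset\ZZ^2$, let $\MA_S$ be the subalgebra of observables supported in $S$, and $\EE_S$ the trace-preserving conditional expectation onto it. Let $q_x$ be the number of particles at $x$. An observable is \emph{neutral} if it conserves the total particle number. We measure localization near $x$ by
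\[
\|a\|_{x,k}=\|a\|+\sup_{r\ge0}\,(1+r)^k\|a-\EE_{B_r(x)}a\|.
\]

Fix $\nu\in(0,1]$. A \emph{short-range Hamiltonian} is a formal sum $H=\sum_x h_x$ of selfadjoint neutral terms with
\[
\|h_x\|\le\nu^{-1},\qquad \|h_x-\EE_{B_r(x)}h_x\|\le \nu^{-1}e^{-\nu r}.
\]
The chemical potential is included in $H$, and no periodicity is required. We write $\tau_t$ for the Heisenberg dynamics. A state $\omega$ is a \emph{ground state} if $\omega(a^*[H,a])\ge0$ for all local $a$. Its GNS space, with cyclic vector $\Psi_\omega$, carries a selfadjoint operator $\HH_\omega\ge0$ with $\HH_\omega a\Psi_\omega=[H,a]\Psi_\omega$. Its spectrum $\Sigma(\HH_\omega)$ is the excitation spectrum.

\begin{definition}\label{def:ins}
A short-range Hamiltonian $H$ with a ground state $\omega$ is an \emph{insulator} if, for some $\gamma,K>0$ and $k\ge3$:
\begin{itemize}
\item[(i)] (Gap.) $\HH_\omega\ge\gamma$ on the orthogonal complement of $\Psi_\omega$.
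\item[(ii)] (Stability.) $\sum_x b_x\le K\HH_\omega$ for every finite family of selfadjoint neutral observables $b_x$ with $b_x\Psi_\omega=0$ and $\|b_x\|_{x,k}\le1$.
\end{itemize}
\end{definition}

Condition (ii) says that $\omega$ remains a ground state under small perturbations that annihilate it. It excludes first-order transitions, at which a boundary could drive the whole sample into a competing phase. Bounds of this type are the central step in proofs of stability of spectral gaps \cite{BHM10,MZ13}. We verify (i) and (ii) for all gapped free fermions in \S\ref{sec:band}, where we also discuss weakly interacting bulks.

A \emph{filter} is a real, even Schwartz function $w$ with $\int w=1$ and $\supp\hat w\subset[-\gamma/4,\gamma/4]$. The low-frequency part of an observable is $\bar a=\int w(t)\tau_t(a)\,dt$. By charge conservation,
\begin{equation}\label{eq:kappa}
q_x-\bar q_x=\sum_y\kappa_{xy},\qquad
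\kappa_{xy}=-\kappa_{yx}=\int w(t)\int_0^t\tau_s\big(i[h_x,q_y]-i[h_y,q_x]\big)\,ds\,dt.
\end{equation}
Let $\Lambda_j$ be the indicator function of $\{x_j\ge0\}$. The Hall conductance of an insulator, in units $e^2/h$, is \cite{BBDF18,KS20}
\begin{equation}\label{eq:sigma}
\sigma=2\pi i\,\omega\big([J_1,J_2]\big),\qquad J_j=\frac12\sum_{x,y}\big(\Lambda_j(x)-\Lambda_j(y)\big)\kappa_{xy}.
\end{equation}
The commutator is expanded term by term and converges absolutely. The number $\sigma$ does not depend on the filter, and for free fermions it is the Chern number used in \cite{DZ23}. We never use that $\sigma$ is quantized.

\begin{assumption}\label{a1}
$(H_+,\omega_+)$ and $(H_-,\omega_-)$ are insulators with Hall conductances $\sigma_+\ne\sigma_-$.
\end{assumption}

Let $\Omega\subset\ZZ^2$ and set $\Omega_+=\Omega$, $\Omega_-=\Omega^c$. The boundary $\partial S$ of a set $S\subset\ZZ^2$ consists of the endpoints of the lattice edges that join $S$ to $S^c$.

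\begin{assumption}\label{a2}
$H_e$ is a short-range Hamiltonian with $\|h^e_x-h^\pm_x\|\le\nu^{-1}e^{-\nu d(x,\partial\Omega)}$ for $x\in\Omega_\pm$.
\end{assumption}

\subsection{Main results}
We start with interfaces of arbitrary shape.

\begin{theorem}\label{thm:fill}
Under Assumptions \ref{a1} and \ref{a2}, let $\omega_e$ be any ground state of $H_e$. If $\Omega$ and $\Omega^c$ both contain arbitrarily large balls, then
\[
\Sigma(\HH_{\omega_e})=[0,\infty).
\]
More precisely, for each $\delta>0$ there is $c>0$, independent of $\Omega$, $H_e$ and $\omega_e$, with the following property. If $\Omega$ and $\Omega^c$ both contain a ball of radius $R\ge1/c$, then $\Sigma(\HH_{\omega_e})$ meets $(E,E+\delta)$ for every $E\in[0,cR^2]$.
\end{theorem}

For quadratic Hamiltonians this contains \cite[Theorem 1]{DZ23}, since a Fermi level outside the one-particle spectrum gives a gapped ground state.

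We turn to finite samples surrounded by vacuum.

\begin{assumption}\label{a3}
$(H_+,\omega_+)$ is an insulator with Hall conductance $\sigma\neq0$, and $\MD\subset\RR^2$ is the interior of a smooth Jordan curve. For each large integer $L$, $\Omega=L\MD\cap\ZZ^2$, and $H_L=\sum_{x\in\Omega}h_x$ is a short-range Hamiltonian with $h_x\in\MA_\Omega$ and $\|h_x-h_x^+\|\le\nu^{-1}e^{-\nu d(x,\partial\Omega)}$.
\end{assumption}

The operator $H_L$ acts on the Fock space over $\Omega$. Let $\MH_L$ be a sector of fixed particle number that contains a ground state of $H_L$. Let $E_0\le E_1\le\cdots$ be the eigenvalues of $H_L$ on $\MH_L$, repeated according to multiplicity.

To state the main result we need a microscopic notion of edge velocity. For a smooth function $f$ on $\overline\MD$, set
\[
A_f=\sum_{x\in\Omega}f(x/L)\,\bar q_x,
\]
where the bar is taken with the dynamics of $H_L$. For real $f$, the double commutator $[A_f,[H_L,A_f]]$ is the low-frequency part of the $f$-sum rule for the potential $f$. Let $s$ denote arclength on $\partial\MD$.

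\begin{definition}\label{def:v}
A smooth function $v:\partial\MD\to(0,\infty)$ is a \emph{velocity bound} if, for some filter, every $E>0$ and every real harmonic $f\in C^\infty(\overline\MD)$,
\begin{equation}\label{eq:v}
\limsup_{L\to\infty}\ L\,\sup_\psi\ \big\langle\psi,[A_f,[H_L,A_f]]\psi\big\rangle\le\frac{|\sigma|}{2\pi}\oint_{\partial\MD}v\,|\partial_sf|^2\,ds.
\end{equation}
The supremum runs over unit vectors of $\MH_L$ in the spectral subspace $\{H_L\le E_0+E\}$.
\end{definition}

\begin{theorem}\label{thm:count}
Under Assumption \ref{a3}, every sufficiently large constant is a velocity bound. If $v$ is any velocity bound and $T=\oint_{\partial\MD}ds/v$, then, with $\lambda_j$ as in \eqref{eq:lambda},
\begin{equation}\label{eq:count}
\limsup_{L\to\infty}\ L\,(E_j-E_0)\le\frac{2\pi}{T}\,\lambda_j\qquad\text{for every } j\ge0.
\end{equation}
\end{theorem}

Thus at least $p(0)+\dots+p(n)$ levels lie within $2\pi(n+o(1))/(LT)$ of the ground state energy. In Wen's model the edge Hamiltonian is $\pi|\sigma|^{-1}\oint v\rho^2\,ds$, where $\rho$ is the edge charge density and $v$ is the speed of the chiral boson. For that model \eqref{eq:v} and \eqref{eq:count} are both equalities, for every $j$. In this sense the constants in \eqref{eq:count} are the best possible.

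Theorem \ref{thm:count} concerns energies of order $1/L$. The last result gives up the constants but reaches extensive edge energies. Let $\mathcal N(E)=\#\{j:E_j\le E_0+E\}$.

\begin{theorem}\label{thm:cardy}
Under Assumption \ref{a3}, there is $C>0$ such that
\[
\ln\mathcal N(E)\ge C^{-1}\sqrt{EL}\qquad\text{for}\quad C/L\le E\le L/C.
\]
\end{theorem}

This is the growth rate in Cardy's formula for a conformal field theory on a circle of length $L$. Taking $E$ to be a small multiple of $L/\beta^2$ gives $\ln\Tr e^{-\beta(H_L-E_0)}\ge cL/\beta$ for $1/c\le\beta\le cL$, with some $c>0$.

\subsection{Sketch of proof}
In the bulk, the observables $\bar q_x$ do not excite the ground state. Stability implies that a low-energy state of $H_e$ differs from the bulk states on a number of sites that is at most proportional to a perimeter. From these facts we derive the current algebra
\begin{equation}\label{eq:KM}
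[A_f,A_g]\approx\frac{i\sigma}{2\pi}\oint f\,dg
\end{equation}
as an \emph{operator} identity on the whole low-energy space.

If the spectrum had a gap at some energy, then for a narrow filter $A_f$ and $A_g$ would preserve the space below that gap. Bounded operators cannot satisfy a canonical commutation relation, and Theorem \ref{thm:fill} follows.

For Theorem \ref{thm:count}, Fourier modes along the edge give approximate creation operators $a_k^*$. We use polynomials in these operators, applied to a ground state $\Psi$, as trial states. The difficulty is that $H_L$ need not be close to a function of these modes. In particular $a_k\Psi$ need not be small, and we have no uniform bound on its norm. We get around this with an exact reordering identity, in which the one term that we cannot estimate has a favorable sign.

For Theorem \ref{thm:cardy}, we cut the edge into many pieces and apply a random unitary of small energy cost in each piece. By \eqref{eq:KM} the unitaries available in one piece do not commute. This forces the resulting mixed state to have exponentially small purity.

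\subsection{Relation to existing results}
For independent electrons, \cite{DZ23} was followed by a bulk-edge correspondence for curved interfaces \cite{DZ24}, by absolutely continuous edge spectrum \cite{DSZ24}, and by a version for $\ZZ_2$-insulators \cite{DSZ25}. Becker and Yang \cite{BY26} obtained absolutely continuous spectrum for half-planes in a mobility gap. All of these are statements about one-particle operators.

With interactions, the relation \eqref{eq:KM} was derived from effective field theory by Wen \cite{W90} and by Fr\"ohlich and Kerler \cite{FK91}. The rigorous theory of the bulk conductance is due to Hastings and Michalakis \cite{HM15}, Bachmann, Bols, De Roeck and Fraas \cite{BBDF18,BBDF20}, and Kapustin and Sopenko \cite{KS20}. The last paper is the closest to ours. It proves that $\sigma$ is locally computable, which makes $\sigma$ an obstruction to a gapped edge. It does not address higher energies or the number of edge levels. We take the filtered charges, which go back to \cite{H04}, from these works. The local formula of \S\ref{sec:marker} is a variant of those in \cite{K06,KS20}.

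Renormalization group methods give edge correlations and transport coefficients for weak interactions and straight edges \cite{AMP18,MP22}, also with quasi-periodic disorder \cite{CMP24}. Edge currents at positive temperature are studied in \cite{LMTW24}. We know of no earlier microscopic result on the counting \eqref{eq:lambda} outside solvable models.

Several other ingredients have classical ancestors. The case $j=1$ of \eqref{eq:count} is a single-mode estimate in the spirit of \cite{F54,GMP86}. The trial states imitate the symmetric polynomials that describe edge states in the lowest Landau level \cite{S90}. Their norm is computed by an approximate form of the Newman--Shapiro isometry \cite{NS66}. Lemma \ref{lem:comm}(c) uses the twist of Bloch and of Lieb, Schultz and Mattis \cite{LSM61}.

\subsection{Open problems}
The theorems apply to any insulator, but we do not verify Definition \ref{def:ins} for a model with fractional $\sigma$. It would be good to do so, and to know whether stability follows from a gap together with uniqueness of the ground state. We also do not exhibit a lattice model with equality in \eqref{eq:count}. For an infinite edge, the spectral type of $\HH_{\omega_e}$ remains to be determined.

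\subsection{Notations}
\begin{itemize}
\item Distances are Euclidean, $B_r(x)$ is the ball in $\ZZ^2$, and $\br{x}=1+|x|$.
\item In integrals, a subset of $\ZZ^2$ stands for the union of the unit squares centered at its points.
\item $a=\MO_x(\epsilon)$ means that $a$ is neutral and $\|a\|_{x,k}\le C_k\epsilon$ for every $k$. An exponent $-\infty$ means that a bound holds for every negative exponent.
\item Constants may depend on $\nu$, $d$, the bulk insulators, the filter, $\MD$ and the constant $C_0$ of \S\ref{sec:main}. In \S\ref{sec:count} they may also depend on the test functions and on $n$. They never depend on $L$, $R$ or the states, and dependence on $E$ is indicated.
\end{itemize}

\section{The main proposition}\label{sec:main}

Let Assumptions \ref{a1} and \ref{a2} hold. Fix a filter and a ground state $\omega_e$. Write $\HH=\HH_{\omega_e}$, and let $P_E$ be its spectral projector on $[0,E]$. For $f\in C_c^\infty(\RR^2)$ set $\bar Q_f=\sum_xf(x)\bar q_x$, using the dynamics of $H_e$. By the spectral theorem, if $\supp\hat w\subset[-\gamma_0,\gamma_0]$ then
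\begin{equation}\label{eq:transfer}
\bar Q_fP_E=P_{E+\gamma_0}\bar Q_fP_E.
\end{equation}

We call real functions $f,g\in C_c^\infty(\RR^2)$ an \emph{$R$-pair}, with $R\ge1$ and constant $C_0$, if $|\nabla^jf|+|\nabla^jg|\le C_0R^{-j}$ for $j=1,2$, and if there is a set $\mathcal Z$ of at most two points such that
\begin{equation}\label{eq:pair}
d(x,\mathcal Z)\le C_0\big(R+d(x,\supp df)+d(x,\supp dg)\big),\qquad x\in\RR^2.
\end{equation}
Condition \eqref{eq:pair} is automatic for functions supported in a ball of radius $O(R)$.

\begin{prop}\label{prop:main}
Let $f,g$ be an $R$-pair and $\mathcal C=i[\bar Q_f,\bar Q_g]$. Then
\begin{equation}\label{eq:central}
\|\mathcal C\|\le C,\qquad \|[\bar Q_f,\mathcal C]\|+\|[\bar Q_g,\mathcal C]\|\le C/R.
\end{equation}
If $df\wedge dg$ is supported in the unit squares of a finite set $S$, and $S_\pm=S\cap\Omega_\pm$, then for all $E\ge0$,
\begin{equation}\label{eq:main}
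\Big\|P_E\Big(\mathcal C+\frac{\sigma_+-\sigma_-}{2\pi}\int_\Omega df\wedge dg\Big)P_E\Big\|\le C\,\frac{R+|\partial S_+|+|\partial S_-|+E}{R^2}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:fill} assuming Proposition \ref{prop:main}]
It is enough to prove the second statement, because the spectrum is closed.

1. Let $B_R(p_\pm)\subset\Omega_\pm$. Take two disks $X,Y$ of equal radius whose boundaries cross at right angles at $p_+$ and $p_-$. By scale invariance, there is an absolute constant $C_1\ge1$ with
\[
d(x,\{p_+,p_-\})\le C_1\big(d(x,\partial X)+d(x,\partial Y)\big).
\]
Let $f,g$ be the indicator functions of $X,Y$, mollified at scale $R/(8C_1)$. They form an $R$-pair with an absolute constant, and $df\wedge dg$ is supported within distance $R/4$ of $\{p_+,p_-\}$. The map $(f,g)$ sends the circle of radius $R/2$ around $p_+$ once around the boundary of $[0,1]^2$. Hence $\int_\Omega df\wedge dg=\pm1$.

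2. Choose a filter with $\gamma_0<\delta$, and apply \eqref{eq:main} with $S_\pm=B_R(p_\pm)$. If $c$ is small, $R\ge1/c$ and $E\le cR^2$, we obtain, after exchanging $f$ and $g$ if necessary,
\[
P_E\,\mathcal C\,P_E\ge c_1P_E,\qquad c_1=\frac{|\sigma_+-\sigma_-|}{4\pi}.
\]

3. Suppose that $\HH$ has no spectrum in $(E,E+\delta)$. By \eqref{eq:transfer}, $\bar Q_f$ and $\bar Q_g$ then preserve the nonzero space $\Ran P_E$. Their restrictions $A,B$ are bounded and selfadjoint, and $i[A,B]\ge c_1$. Thus $\frac{d}{dt}e^{itA}Be^{-itA}\ge c_1$ for all $t$, which contradicts the boundedness of $B$.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}

\subsection{On short-range Hamiltonians}\label{sec:local}
The following consequences of the Lieb--Robinson bound are proved in Appendix \ref{app}. If $a=\MO_x(1)$ and $b=\MO_y(1)$, then
\begin{gather}
[a,b]=\MO_x\big(\br{x-y}^{-\infty}\big),\label{eq:L1}\\
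\|\tau_t(a)\|_{x,k}\le C_k\br{t}^k\|a\|_{x,k},\label{eq:L2}\\
\|\tau^e_t(a)-\tau^\pm_t(a)\|\le C_k\br{t}^{k+3}\br{d(x,\partial\Omega)}^{-k}\qquad\text{if } x\in\Omega_\pm.\label{eq:L3}
\end{gather}
The bound \eqref{eq:L2} holds for every neutral $a$. In particular $\bar q_x,\bar h_x=\MO_x(1)$ and $\kappa_{xy}=\MO_x(\br{x-y}^{-\infty})$.

For $a=\MO_x(1)$, neutrality gives $\sum_y[q_y,a]=0$. Since $\kappa$ is antisymmetric, \eqref{eq:kappa} gives $\sum_y[\bar q_y,a]=0$ as well. Therefore
\begin{equation}\label{eq:grad}
[\bar Q_f,a]=\sum_y\big(f(y)-f(x)\big)[\bar q_y,a]=\MO_x\big(\|\nabla f\|_\infty\big).
\end{equation}

The local observables used below are built from the $q_y$ and $h^e_y$ by time averages with rapidly decaying weights, commutators, and sums with polynomial weights as in \eqref{eq:grad}. Such an observable $a_x=\MO_x(1)$, with $x\in\Omega_\pm$, has a \emph{bulk counterpart} $a_x^\pm$, defined by the same formula with $H_\pm$ in place of $H_e$. Assumption \ref{a2} and \eqref{eq:L1}--\eqref{eq:L3} give
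\begin{equation}\label{eq:match}
\|a_x-a_x^\pm\|\le C\br{d(x,\partial\Omega)}^{-3}.
\end{equation}
Indeed, terms involving a site farther than $d(x,\partial\Omega)/2$ from $x$ are negligible by \eqref{eq:L1}, and the other terms are compared one by one.

\subsection{Low-energy states}
Let $(H,\omega)$ be an insulator. We call an observable $a$ \emph{inert} if $\Psi_\omega$ is an eigenvector of both $a$ and $a^*$. In that case $\omega([a,b])=0$ for every $b$. The commutator of two inert observables is inert and has expectation zero. By the gap condition, $\int w(t)\tau_t(a)\,dt$ is inert whenever $\supp\hat w\subset(-\gamma,\gamma)$. In particular $\bar q_x$ and $\bar h_x$ are inert in the bulk.

The next lemma is the only place where the proofs of the theorems use stability.

\begin{lemma}\label{lem:defect}
Let $S$ be a finite subset of $\Omega_\pm$. For $x\in S$, let $a_x$ satisfy \eqref{eq:match}, where $a_x^\pm=\MO_x(1)$ is inert for $\omega_\pm$. Then for every unit vector $\psi\in\Ran P_E$,
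\[
\sum_{x\in S}\big|\br{\psi,a_x\psi}-\omega_\pm(a_x^\pm)\big|\le C\big(|\partial S|+E\big).
\]
\end{lemma}

\begin{proof}
1. We treat the sign $+$, and write $\varphi(a)=\br{\psi,a\psi}$. Set $\epsilon_x=\br{d(x,\partial S)}^{-3}$, so that $\sum_{x\in\ZZ^2}\epsilon_x\le C|\partial S|$. For $x\in S$ we have $d(x,\partial\Omega)\ge d(x,\partial S)$. We may thus replace $a_x$ by $a_x^+$, and $h_x^e$ by $h_x^+$, in sums over $S$. Taking real and imaginary parts of $a_x^+-\omega_+(a_x^+)$ and adjusting signs, it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{x\in S}\varphi(b_x)\le C\big(|\partial S|+E\big)
\end{equation}
for families $b_x$ as in Definition \ref{def:ins}(ii).

2. Given a state $\rho$, we define a map that resets $S$ to $\rho$. The algebra $\MA_S$ is a full matrix algebra. Let $\sum_ip_i|i\rangle\langle i|$ be the density matrix of $\rho$ on it, and set
\[
e_{ij}=\sqrt{p_i}\,|i\rangle\langle j|,\qquad \mathcal R_\rho(a)=\sum_{i,j}e_{ij}^*ae_{ij}.
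\]
Then $\mathcal R_\rho(a)=\rho(a)$ for $a\in\MA_S$, and $\mathcal R_\rho(a)=a$ for neutral $a\in\MA_{S^c}$. So for neutral $a$, up to an error $C\epsilon_x\|a\|_{x,3}$, $\mathcal R_\rho(a)$ equals $\rho(a)$ if $x\in S$, and equals $a$ if $x\notin S$.

3. Set $\Delta=\sum_{x\in S}(\varphi-\omega_+)(h_x^+)$. With $\rho=\omega_+$, positivity of $\HH$ gives
\[
0\le\sum_{i,j}\br{e_{ij}\psi,\HH e_{ij}\psi}
=\br{\psi,\HH\psi}+\sum_x\varphi\big(\mathcal R_\rho(h^e_x)-h^e_x\big)\le E-\Delta+C|\partial S|.
\]
Now take $\rho=\varphi$, and evaluate the stability inequality on the vectors $e_{ij}\Psi_{\omega_+}$. Summing over $i,j$ gives
\[
\sum_{x\in S}\varphi(b_x)-C|\partial S|\le K\sum_x\omega_+\big(\mathcal R_\rho(h_x^+)-h_x^+\big)\le K\Delta+C|\partial S|.
\]
The two inequalities imply \eqref{eq:goal}.
\end{proof}

\subsection{A local formula for the conductance}\label{sec:marker}
For any short-range Hamiltonian, set
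\[
t_{xyz}=i[q_x+\bar q_x,\kappa_{yz}].
\]
If the triangle $xyz$ has diameter $\varrho$, then $t_{xyz}=\MO_x(\br{\varrho}^{-\infty})$. Moreover $t_{xyz}=-t_{xzy}$ and $\sum_xt_{xyz}=0$. Let $\zeta\in\RR^2$ lie on no line through two lattice points, and let $\wind_\zeta(x,y,z)\in\{0,\pm1\}$ be the winding number of the triangle around $\zeta$. We define
\[
m(\zeta)=\frac12\sum_{x,y,z}\wind_\zeta(x,y,z)\,t_{xyz}.
\]
This is $\MO_p(1)$, where $p$ is the lattice point nearest to $\zeta$.

\begin{lemma}\label{lem:marker}
For an insulator, $\sigma$ does not depend on the filter, and $\omega(m(\zeta))=\sigma/2\pi$ for every $\zeta$ as above.
\end{lemma}

\begin{proof}
1. Since $\bar q_x$ is inert, \eqref{eq:kappa} gives $\omega([J_j,a])=\sum_x\Lambda_j(x)\,\omega([q_x,a])$ for $a=\MO_y(1)$. The right side does not involve the filter. So in \eqref{eq:sigma} we can change the filter in $J_1$, and then in $J_2$. The same identity and $\sum_xt_{xyz}=0$ give
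\begin{equation}\label{eq:cup}
\frac{\sigma}{2\pi}=\frac12\sum_{x,y,z}\big(\Lambda_1(x)-\Lambda_1(y)\big)\big(\Lambda_2(y)-\Lambda_2(z)\big)\,\omega(t_{xyz}).
\end{equation}

2. We have $\sum_z\omega(t_{xyz})=\omega(i[q_x+\bar q_x,q_y-\bar q_y])=0$. Thus the sum of $\omega(t_{xyz})$ over any one of its three indices vanishes.

3. For a function $n(x,y)$, write $\delta n(x,y,z)=n(x,y)+n(y,z)-n(x,z)$. The coefficient in \eqref{eq:cup} is $\delta n_1$, where $n_1(x,y)=\Lambda_1(x)(\Lambda_2(y)-\Lambda_2(x))$. Take a polygonal path from $\zeta$ to infinity that avoids $\ZZ^2$ and eventually follows the line $x_2=-1/2$ to the right. Let $n_2(x,y)$ be its intersection number with the segment from $x$ to $y$, upward crossings of the final half-line being positive. Then $\wind_\zeta=\delta n_2$.

The difference $n_1-n_2$ is bounded, and vanishes unless $|x|\le C_\zeta\br{x-y}$. Hence each of the three terms of $\delta(n_1-n_2)$ is absolutely summable against $\omega(t_{xyz})$. Each sum vanishes by Step 2.
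\end{proof}

\subsection{The anomalous commutator}

\begin{proof}[Proof of Proposition \ref{prop:main}]
1. By \eqref{eq:kappa} and $[q_x,q_y]=0$,
\[
i[\bar q_x,\bar q_y]=\sum_z\big(i[\bar q_y,\kappa_{xz}]-i[q_x,\kappa_{yz}]\big).
\]
Let $\eta(x,y)=\frac12(f(x)g(y)-f(y)g(x))$. Then $\mathcal C=\sum\eta(x,y)\,i[\bar q_x,\bar q_y]=-\sum\eta(x,y)\,t_{xyz}$. Using $t_{xyz}=-t_{xzy}$ and $\sum_xt_{xyz}=0$, we obtain the exact formula
\begin{equation}\label{eq:area}
\mathcal C=-\frac12\sum_{x,y,z}\delta\eta(x,y,z)\,t_{xyz}.
\end{equation}
Here $\delta\eta(x,y,z)$ is the signed area of the triangle whose vertices are the images of $x,y,z$ under $(f,g)$.

2. For a triangle of diameter $\varrho$, Taylor's formula gives
\[
|\delta\eta(x,y,z)|\le\frac{C\varrho^2}{R^2},\qquad
\Big|\delta\eta(x,y,z)-\int\wind_\zeta(x,y,z)\,df\wedge dg\Big|\le\frac{C\varrho^3}{R^3}.
\]
Both $\delta\eta$ and the integral vanish unless the triangle meets $\supp df$ and $\supp dg$. By \eqref{eq:pair}, this leaves at most $C(R+\varrho)^2$ choices of $x$. Together with \eqref{eq:grad} and the decay of $t_{xyz}$, this proves \eqref{eq:central}, as well as
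\begin{equation}\label{eq:stream}
\Big\|\mathcal C+\int m(\zeta)\,df\wedge dg\Big\|\le\frac CR.
\end{equation}

3. Let $w_1$ be a real, even Schwartz function with $\hat w_1=1$ on $[-\gamma/2,\gamma/2]$ and $\supp\hat w_1\subset(-\gamma,\gamma)$. The operator $\mathcal C$ changes the energy by at most $\gamma/2$, so time averaging against $w_1$ leaves it unchanged. Hence \eqref{eq:stream} also holds with $m(\zeta)$ replaced by $m_1(\zeta)=\int w_1(t)\tau_t(m(\zeta))\,dt$.

The bulk counterpart of $m_1(\zeta)$ is inert, and has expectation $\sigma_\pm/2\pi$ by Lemma \ref{lem:marker}. Apply Lemma \ref{lem:defect} on $S_+$ and on $S_-$, with $a_x$ equal to $R^2$ times the integral of $m_1\,df\wedge dg$ over the unit square at $x$. Since $\int_{\Omega^c}df\wedge dg=-\int_\Omega df\wedge dg$, we obtain \eqref{eq:main}.
\end{proof}

\section{Counting the edge levels}\label{sec:count}

In this section we prove Theorem \ref{thm:count}. A sample is an interface with the vacuum. Namely, let $H_-=\gamma\sum_xq_x$, which is an insulator with $\sigma_-=0$ by Proposition \ref{prop:band} below, and let $H_e=H_L+\gamma\sum_{x\notin\Omega}q_x$ (decreasing $\nu$ if necessary). Fix a normalized ground state $\Psi\in\MH_L$ of $H_L$, and leave the sites outside $\Omega$ empty. This defines a ground state of $H_e$, whose GNS space contains $\MH_L$.

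From now on we restrict all operators to $\MH_L$. There $\HH=H_L-E_0$ and $\bar Q_{f(\cdot/L)}=A_f$, for any extension of $f$ to $C_c^\infty(\RR^2)$. Since $\partial\MD$ is smooth,
\begin{equation}\label{eq:perim}
|\partial\Omega|\le CL,\qquad |\partial(\Omega\cap B_r(x))|\le Cr\quad\text{for } r\ge1.
\end{equation}

\subsection{Commutator estimates}
For a sequence of operators $X=X_L$, we write $X=O_P(\epsilon_L)$ if there is $E'$, independent of $L$, such that
\[
XP_E=P_{E+E'}XP_E\quad\text{and}\quad\|XP_E\|\le C_E\,\epsilon_L\qquad\text{for every } E\ge0.
\]
Such bounds multiply under products. By \eqref{eq:transfer}, the first condition holds for every polynomial in $\HH$ and the $A_f$.

\begin{lemma}\label{lem:comm}
For smooth complex functions $f,g,f_1,\dots,f_r$ on $\overline\MD$:
\begin{itemize}
\item[(a)] $[A_f,A_g]=\frac{i\sigma}{2\pi}\oint_{\partial\MD}f\,dg+O_P(L^{-1})$.
\item[(b)] If $r\ge2$ and $X$ is $A_g$ or $\HH$, then $\ad_{A_{f_1}}\cdots\ad_{A_{f_r}}X=O_P(L^{1-r})$.
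\item[(c)] $[\HH,A_f]=O_P(L^{-1/3})$.
\end{itemize}
\end{lemma}

\begin{proof}
By linearity we may take the functions real. Part (a) is Proposition \ref{prop:main} with $R=L$ and $S$ a ball of radius $O(L)$, combined with \eqref{eq:perim} and Stokes' formula.

For (b), write $A_g=\sum_{x\in\Omega}g(x/L)\bar q_x$ and $H_L=\sum_{x\in\Omega}\bar h_x$. By \eqref{eq:grad}, the nested commutator equals $L^{-r}\sum_{x\in\Omega}a_x$ with $a_x=\MO_x(1)$. The bulk counterpart of $a_x$ is a sum of commutators of inert observables, so it is inert with expectation zero. Lemma \ref{lem:defect} now gives, for unit vectors $\psi\in\Ran P_E$,
\begin{equation}\label{eq:sum}
\sum_{x\in\Omega}|\br{\psi,a_x\psi}|\le C(L+E).
\end{equation}
This proves (b). We also see that the operator norm of the nested commutator is at most $CL^{2-r}$.

For (c), take a unit vector $\psi\in\Ran P_E$ and expand to third order. We use (b) for the second-order term and the norm bound for the remainder:
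\[
0\le\br{e^{itA_f}\psi,\HH e^{itA_f}\psi}\le E+t\br{\psi,i[\HH,A_f]\psi}+\frac{C_Et^2}{L}+\frac{C|t|^3}{L}.
\]
Choosing $t=\pm L^{1/3}$ proves (c).
\end{proof}

\subsection{Velocity bounds}

\begin{lemma}\label{lem:finite}
Every sufficiently large constant is a velocity bound.
\end{lemma}

\begin{proof}
Fix a filter, a real harmonic $f$, and unit vectors $\psi_L\in\Ran P_E$. For $i,j\in\{1,2\}$ set
\[
a_x^{ij}=\sum_{y,z}(y-x)_i(z-x)_j\,[\bar q_y,[\bar h_x,\bar q_z]],\qquad
\mu_L=\frac1L\sum_{x\in\Omega}\sum_{i,j}|\br{\psi_L,a^{ij}_x\psi_L}|\,\delta_{x/L}.
\]
We expand $f$ to first order in \eqref{eq:grad} and bound the remainder as in \eqref{eq:sum}. This gives
\[
L\,\big\langle\psi_L,[A_f,[\HH,A_f]]\psi_L\big\rangle\le\int|\nabla f|^2\,d\mu_L+o(1).
\]
By Lemma \ref{lem:defect} and \eqref{eq:perim}, the measures $\mu_L$ have bounded mass, and any weak limit $\mu$ gives mass at most $C_2r$ to every disk of radius $r$. The constant $C_2$ does not depend on $f$ or $E$.

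We use Carleson's theorem \cite{C62}: if a measure on the open unit disk gives mass at most $C_2r$ to disks of radius $r$, then $H^2$ embeds in its $L^2$ space, with norm depending only on $C_2$. The Riemann map of $\MD$ is a diffeomorphism up to the boundary, so the theorem applies to the holomorphic function $\partial_1f-i\partial_2f$ on $\MD$. The part of $\mu$ carried by $\partial\MD$ is at most a constant times $ds$. Hence
\[
\int|\nabla f|^2d\mu\le C_3\oint|\nabla f|^2ds\le C_4\oint|\partial_sf|^2ds,
\]
with constants independent of $f$ and $E$. For the last step, note that on the unit circle the normal and tangential derivatives of a harmonic function have the same $L^2$ norm.
\end{proof}

Now fix a velocity bound $v$ together with its filter, and an integer $n\ge1$. Parametrize $\partial\MD$ counterclockwise by $\theta=\frac{2\pi}{T}\int ds/v\in\RR/2\pi\ZZ$. For $1\le k\le n$, let $f_k$ be the harmonic extension of $(k|\sigma|)^{-1/2}e^{-ik\sgn(\sigma)\theta}$, and set
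\[
a_k^*=A_{f_k},\qquad a_k=A_{\overline{f_k}}.
\]
Lemma \ref{lem:comm}(a) and a change of variables give
\begin{equation}\label{eq:ccr}
[a_k,a_l^*]=\delta_{kl}+O_P(L^{-1}),\qquad
\frac{|\sigma|}{2\pi}\oint v\,\overline{\partial_sf_k}\,\partial_sf_l\,ds=\frac{2\pi k}{T}\,\delta_{kl}.
\end{equation}
We need a version of \eqref{eq:v} with vector coefficients.

\begin{lemma}\label{lem:matrix}
For each $E$, uniformly in $u_1,\dots,u_n\in\Ran P_E$, we have as $L\to\infty$
\[
L\,\operatorname{Re}\sum_{k,l}\big\langle u_l,[a_k,[\HH,a_l^*]]u_k\big\rangle\le\sum_k\Big(\frac{2\pi k}{T}+o(1)\Big)\|u_k\|^2.
\]
\end{lemma}

\begin{proof}
1. Let $M(f,g)=\frac L2\big([A_f,[\HH,A_g]]+[A_g,[\HH,A_f]]\big)$. This is symmetric and bilinear in $f,g$, and selfadjoint when they are real. The left side of the claim equals $\sum_{k,l}\br{u_l,M(\overline{f_k},f_l)u_k}$.

As in the proof of Lemma \ref{lem:comm}, $M(f,g)=L^{-1}\sum_{x\in\Omega}a_x$, where the $a_x=\MO_x(1)$ have inert bulk counterparts with expectation zero. By \eqref{eq:sum}, $\limsup_L\|M(f,g)P_E\|$ is bounded independently of $E$. The commutator of two such operators has the form $L^{-2}\sum_x\sum_y[a_x,a_y']$. It is $O_P(L^{-1})$, again by Lemma \ref{lem:defect}.

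2. Suppose that the claim fails along a subsequence of $L$, with $\sum_k\|u_k\|^2=1$. Take a free ultrafilter on that subsequence. Consider the bounded sequences $(\psi_L)$ that lie in $\Ran P_{E'}$ for some $E'$ independent of $L$. The ultralimit of inner products makes them, after quotient and completion, a Hilbert space $\mathcal K$.

Let $V$ be the real span of the real and imaginary parts of $f_1,\dots,f_n$. By Step 1, the $M(f,g)$ with $f,g\in V$ define \emph{commuting} bounded selfadjoint operators on $\mathcal K$. By \eqref{eq:v}, they satisfy $M(f,f)\le\frac{|\sigma|}{2\pi}\oint v|\partial_sf|^2ds$.

At each point of their joint spectrum, $M$ is therefore a real symmetric form on $V$ obeying this bound. The bound extends to the associated Hermitian forms. By \eqref{eq:ccr}, the matrix $\big(\frac{2\pi k}{T}\delta_{kl}-M(\overline{f_k},f_l)\big)_{kl}$ is nonnegative at each such point, and so is its transpose. The spectral theorem then gives the claimed inequality in $\mathcal K$ with no error term. This is a contradiction.
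\end{proof}

\subsection{Trial states}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Lemma \ref{lem:finite}, only \eqref{eq:count} remains to be proved.

1. The \emph{weight} of a multi-index $\alpha=(\alpha_1,\dots,\alpha_n)$ is $\sum_kk\alpha_k$. Let $\mathcal P_n$ be the span of the monomials of weight at most $n$. It has dimension $p(0)+\dots+p(n)$. Introduce commuting formal variables $y_k,z_k$, and set
\[
Y=\sum_ky_ka_k,\qquad Z=\sum_kz_ka_k^*.
\]
For $F\in\mathcal P_n$ let $F(a^*)=F(\partial_z)e^Z|_{z=0}$, the symmetrically ordered polynomial in the $a_k^*$. Its adjoint is $\overline F(\partial_y)e^Y|_{y=0}$. Define
\[
\Phi_F=F(a^*)\Psi,\qquad u_\alpha=\big((\partial^\alpha F)(a^*)\big)^*\Psi,\qquad U=\sum_\alpha\frac{\|u_\alpha\|^2}{\alpha!}.
\]
The vectors $u_\alpha$ lie in $\Ran P_{n\gamma}$, and vanish when $\alpha$ has weight larger than $n$. If $F\ne0$, then some $\partial^\alpha F$ is a nonzero constant, so $U>0$.

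For a formal series $X=\sum y^\alpha z^\beta X_{\alpha\beta}$ with operator coefficients, the Leibniz rule gives
\[
\db{X}:=\overline F(\partial_y)F(\partial_z)\br{\Psi,e^ZXe^Y\Psi}\Big|_{y=z=0}=\sum_{\alpha,\beta}\br{u_\beta,X_{\alpha\beta}u_\alpha}.
\]
We write $X=O_P(\epsilon)$ if this holds for each coefficient. In that case $|\db X|\le C\epsilon U$, uniformly in $F$. Note also that $\db{e^{y\cdot z}}=U$.

2. We compute the norm of $\Phi_F$. Let $\Gamma=e^{-Z}e^Ye^Ze^{-Y}$, so that $e^Ye^Z=e^Z\Gamma e^Y$. By the Baker--Campbell--Hausdorff formula, $\log\Gamma$ is $[Y,Z]$ plus nested commutators of length at least three. By \eqref{eq:ccr} and Lemma \ref{lem:comm}(b),
\[
\Gamma=e^{y\cdot z}+\Gamma',\qquad\Gamma'=O_P(L^{-1}).
\]
Therefore
\begin{equation}\label{eq:norm}
\|\Phi_F\|^2=\db\Gamma=\big(1+O(L^{-1})\big)U.
\end{equation}
In particular, the linear map $F\mapsto\Phi_F$ is injective for large $L$.

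3. We compute the energy of $\Phi_F$. Set
\[
\HH_1=e^{-Z}\HH e^Z,\qquad\HH_2=e^Y\HH e^{-Y},\qquad\HH_{12}=e^Y\HH_1e^{-Y}.
\]
Then $e^Y\HH e^Z=e^Z\,\Gamma\HH_{12}\,e^Y$, so that $\br{\Phi_F,\HH\Phi_F}=\db{\Gamma\HH_{12}}$. Because $\HH\Psi=0$, we have $\db{X\HH_2}=\db{\HH_1X}=0$ for every series $X$. Since $e^{y\cdot z}$ is scalar, it follows that
\begin{equation}\label{eq:exact}
\br{\Phi_F,\HH\Phi_F}=\db{e^{y\cdot z}(\HH_{12}-\HH_1-\HH_2)}+\db{\Gamma'(\HH_{12}-\HH_2)}.
\end{equation}
By Lemma \ref{lem:comm}(b) and (c),
\begin{align*}
\HH_{12}-\HH_2&=e^{\ad Y}(e^{-\ad Z}-1)\HH=O_P(L^{-1/3}),\\
\HH_{12}-\HH_1-\HH_2&=-\HH+(e^{\ad Y}-1)(e^{-\ad Z}-1)\HH=-\HH+[Y,[\HH,Z]]+O_P(L^{-2}).
\end{align*}
Let $e_k$ denote the unit multi-indices. Inserting these bounds in \eqref{eq:exact}, we obtain
\begin{multline}\label{eq:energy}
\br{\Phi_F,\HH\Phi_F}+\sum_\alpha\frac{\br{u_\alpha,\HH u_\alpha}}{\alpha!}\\
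=\sum_\alpha\frac1{\alpha!}\sum_{k,l}\big\langle u_{\alpha+e_l},[a_k,[\HH,a_l^*]]u_{\alpha+e_k}\big\rangle+O(L^{-4/3})\,U.
\end{multline}

4. The sum on the left of \eqref{eq:energy} is nonnegative. We drop it, take real parts, and apply Lemma \ref{lem:matrix} for each $\alpha$:
\begin{align*}
L\br{\Phi_F,\HH\Phi_F}&\le\frac{2\pi}T\sum_\alpha\sum_k\frac{k\,\|u_{\alpha+e_k}\|^2}{\alpha!}+o(1)\,U\\
&=\frac{2\pi}T\sum_\alpha\Big(\sum_kk\alpha_k\Big)\frac{\|u_\alpha\|^2}{\alpha!}+o(1)\,U
\le\Big(\frac{2\pi n}T+o(1)\Big)U.
\end{align*}
By \eqref{eq:norm}, the Rayleigh quotient of $L\HH$ is at most $2\pi n/T+o(1)$ on a subspace of $\MH_L$ of dimension $p(0)+\dots+p(n)$. The min-max principle gives \eqref{eq:count} for every $j$ with $\lambda_j=n$.
\end{proof}

\section{The entropy of the edge}

\begin{proof}[Proof of Theorem \ref{thm:cardy}]
We keep the setting of \S\ref{sec:count} and fix a filter. Let $\ell_0\le\ell\le L/\ell_0$, where $\ell_0$ is a large constant.

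1. Choose $N$ points $p_j$ on the curve $L\partial\MD$, at mutual distances at least $20\ell$, with $N$ comparable to $L/\ell$. Rescaling two fixed bump functions in tubular coordinates, we obtain $\ell$-pairs $f_j,g_j$ supported within distance $2\ell$ of $p_j$, with $\oint_{L\partial\MD}f_j\,dg_j=-\sgn\sigma$.

Let $A_j$ be the image of $\sum_{x\in\Omega}f_j(x)\bar q_x$ under $\EE_{B_{4\ell}(p_j)}$, and define $B_j$ in the same way from $g_j$. The truncation changes these operators, and their commutators with $\HH$, by $O(\ell^{-\infty})$. Operators with different $j$ now commute exactly. Set $\mathcal C_j=i[A_j,B_j]$ and $c_0=|\sigma|/8\pi$. Proposition \ref{prop:main} and \eqref{eq:perim} give
\begin{equation}\label{eq:window}
\|\mathcal C_j\|\le C,\qquad\|[A_j,\mathcal C_j]\|+\|[B_j,\mathcal C_j]\|\le C/\ell,\qquad\br{\Psi,\mathcal C_j\Psi}\ge2c_0.
\end{equation}

Fix a constant $a\in(0,1]$ with $2a^2\|\mathcal C_j\|\le1$. Let $W_j$ be independent random unitaries, equal to $1$, $e^{iaA_j}$, $e^{iaB_j}$ with probabilities $\frac23,\frac16,\frac16$. Set $W=\prod_jW_j$, and write $\mathbf E$ for the expectation.

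2. We claim that for every outcome,
\begin{equation}\label{eq:cost}
\br{W\Psi,\HH W\Psi}\le CN/\ell.
\end{equation}
Expand $\br{W_j\Psi,\HH W_j\Psi}$ in $a$ as in Lemma \ref{lem:comm}(c). The terms of order zero and one vanish because $\HH\Psi=0$. In the higher terms, the $\bar h_x$ with $x\notin B_{4\ell}(p_j)$ contribute $O(\ell^{-\infty})$. The second-order term is then $O(1/\ell)$ by Lemma \ref{lem:defect} and \eqref{eq:perim}, and the remainder is $O(1/\ell)$ in norm by \eqref{eq:grad}.

Moreover $W_j^*H_LW_j-H_L$ is within $O(\ell^{-\infty})$ of a neutral observable supported in $B_{8\ell}(p_j)$, which commutes with the other $W_i$. A telescoping sum gives \eqref{eq:cost}.

3. Let $W_j'$ be an independent copy of $W_j$. On $\MH_L\otimes\MH_L$, consider the selfadjoint operators
\[
G_j=\mathbf E\big[W_j^*W_j'\otimes(W_j^*W_j')^*\big],\qquad D_j=\mathcal C_j\otimes1+1\otimes\mathcal C_j.
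\]
Since $W_j=W_j'$ with probability $\frac12$, we have $G_j\ge0$. Put $\mathcal U=e^{iaA_j}\otimes e^{-iaA_j}$ and $\mathcal V=e^{iaB_j}\otimes e^{-iaB_j}$, and write $|X|^2=X^*X$. Each unordered pair of distinct outcomes contributes a nonnegative term to $1-G_j$. Keeping two of them,
\[
1-G_j\ge\frac19\big(|1-\mathcal U|^2+|1-\mathcal V|^2\big)\ge\frac1{72}\,|1-\mathcal U^*\mathcal V^*\mathcal U\mathcal V|^2.
\]
By \eqref{eq:window}, $e^{-iaA_j}B_je^{iaA_j}=B_j-a\mathcal C_j+O(1/\ell)$, and hence
\[
e^{-iaA_j}e^{-iaB_j}e^{iaA_j}e^{iaB_j}=e^{ia^2\mathcal C_j}+O(1/\ell).
\]
The same holds with $a$ replaced by $-a$. So $\mathcal U^*\mathcal V^*\mathcal U\mathcal V=e^{ia^2D_j}+O(1/\ell)$, and $G_j\le1-c_1D_j^2+C/\ell$ with $c_1=a^4/144$. As $D_j^2\ge2c_0D_j-c_0^2$,
\[
0\le G_j\le\exp\big(-2c_0c_1D_j+c_0^2c_1+C/\ell\big).
\]
For different $j$ these inequalities live in commuting algebras, so they can be multiplied.

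4. Let $\Phi$ be the normalized projection of $\Psi$ on the spectral subspace $\{\sum_j\mathcal C_j\ge c_0N\}$. By \eqref{eq:window}, $\br{\Phi,\Psi}\ge c_2$ for a constant $c_2>0$. Let $\rho=\mathbf E\,|W\Phi\rangle\langle W\Phi|$. The vector $\Phi\otimes\Phi$ lies in the spectral subspace $\{\sum_jD_j\ge2c_0N\}$. For large $\ell_0$, Step 3 therefore gives
\[
\Tr\rho^2=\Big\langle\Phi\otimes\Phi,\prod_jG_j\,\Phi\otimes\Phi\Big\rangle\le e^{-3c_0^2c_1N+CN/\ell}\le e^{-c_0^2c_1N}.
\]

5. Take $E=C_5L/\ell^2$ with a large constant $C_5$. By \eqref{eq:cost} and Markov's inequality, $\|(1-P_E)W\Psi\|\le c_2/2$. Hence $\|P_EW\Phi\|\ge|\br{W\Phi,P_EW\Psi}|\ge c_2/2$, and
\[
c_2^2/4\le\Tr(P_E\rho)\le\big(\mathcal N(E)\Tr\rho^2\big)^{1/2}.
\]
Thus $\ln\mathcal N(E)\ge c_0^2c_1N-C$. Since $N$ is comparable to $\sqrt{EL}$, letting $\ell$ vary proves the theorem.
\end{proof}

\section{Band insulators}\label{sec:band}

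We check that Definition \ref{def:ins} covers all the bulk Hamiltonians of \cite{DZ23}. For these, the three theorems hold with arbitrary short-range interactions along the edge and no further hypothesis. The proof uses the doubling trick of \cite{H19}.

\begin{prop}\label{prop:band}
Let $h$ be a selfadjoint operator on $\ell^2(\ZZ^2,\CC^d)$ with exponentially decaying kernel and $|h|\ge\gamma>0$. Its second quantization, together with the quasi-free state $\omega$ of $P=\mathbf 1_{(-\infty,0)}(h)$, is an insulator.
\end{prop}

\begin{proof}
1. The GNS space is the Fock space of particles and holes. If $\mathsf N$ counts them, then $\HH_\omega\ge\gamma\mathsf N$. This gives the gap. It remains to show that $\sum_xb_x\le C\mathsf N$ for the families in Definition \ref{def:ins}(ii), with $k=3$.

2. Add a second layer of fermions in the quasi-free state of $1-P$. The unitary
\[
\begin{pmatrix}P&1-P\\1-P&P\end{pmatrix}=\exp\left(\frac{i\pi}2\begin{pmatrix}1-P&P-1\\P-1&1-P\end{pmatrix}\right)
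\]
conjugates $P\oplus(1-P)$ to $1\oplus0$. The kernel of $P$ decays exponentially \cite[Lemma 3.1]{DZ23}, so the induced automorphism satisfies \eqref{eq:L2}. It turns the doubled state into a product state $\Psi_0$, with one layer full and one empty. It turns $b_x$ into a selfadjoint $b_x'$ with $b_x'\Psi_0=0$ and $\|b_x'\|_{x,3}\le C$. The total number of particles and holes becomes a sum $\sum_y\mathsf n_y$ of on-site terms.

3. Let $b_{x,j}$ be the partial expectation of $b_x'$ in $\Psi_0$ over the sites outside $B_{2^j}(x)$, and set $b_{x,-1}=0$. The difference $b_{x,j}-b_{x,j-1}$ is selfadjoint, is supported in $B_{2^j}(x)$, annihilates $\Psi_0$, and has norm at most $C8^{-j}$. It is therefore at most $C8^{-j}\sum_{y\in B_{2^j}(x)}\mathsf n_y$. Summing over $j$ and $x$ gives $\sum_xb_x'\le C\sum_y\mathsf n_y$. We undo the automorphism and restrict to vectors with no excitation in the second layer. This gives $\sum_xb_x\le C\mathsf N$.
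\end{proof}

\begin{remark}
Stability persists along gapped paths of the usual kind. Let $(H_0,\omega_0)$ be an insulator and $V$ a short-range Hamiltonian. Suppose that $H_s=H_0+sV$ has uniformly gapped ground states $\omega_s=\omega_0\circ\alpha_s$, where $\alpha_s$ is generated by a time-dependent sum of terms $\MO_x(1)$. Then $\alpha_s(\bar h_x^s)-\bar h^0_x$ is inert for $\omega_0$. It is $\MO_x(|s|^{1/2})$, by Duhamel's formula and \eqref{eq:interp}. After identifying the GNS spaces, condition (ii) for $\omega_0$ gives $\HH_{\omega_s}\ge\frac12\HH_{\omega_0}$ for small $s$. Condition (ii) for $\omega_s$ follows, with a larger $k$. The stability theory of weakly interacting band insulators \cite{H19,DS19,NSY18} is a source of such paths.
\end{remark}

\appendix
\section{Proof of the locality estimates}\label{app}

\begin{proof}[Proof of \eqref{eq:L1}]
The quantity $\|a-\EE_{B_r(x)}a\|$ is at most $2\|a\|$, and at most $\br r^{-2k}\|a\|_{x,2k}$. Taking the geometric mean gives
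\begin{equation}\label{eq:interp}
\|a\|_{x,k}\le3\,\|a\|^{1/2}\|a\|_{x,2k}^{1/2}.
\end{equation}
Neutral observables with disjoint supports commute. Truncating $a$ and $b$ to balls of radius $|x-y|/3$, we get
\begin{equation}\label{eq:commnorm}
\|[a,b]\|\le C_k\br{x-y}^{-k}\|a\|_{x,k}\|b\|_{y,k}.
\end{equation}
Also $\|[a,b]\|_{x,k}\le C_k\br{x-y}^k$. Now apply \eqref{eq:interp}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:L2}]
We use the Lieb--Robinson bound for fermions in the following form \cite[\S\S3--4]{NSY18}. There are $C,c>0$, depending only on $\nu$, such that for neutral $a'\in\MA_{B_{r/2}(x)}$,
\[
\|\tau_t(a')-\EE_{B_r(x)}\tau_t(a')\|\le C\br r^2e^{C|t|-cr}\|a'\|.
\]
For $r\ge2C|t|/c$, we apply it to $a'=\EE_{B_{r/2}(x)}a$ and use $\|a-a'\|\le C_k\br r^{-k}\|a\|_{x,k}$. For smaller $r$, the trivial bound $2\|a\|$ suffices.
\end{proof}

\begin{proof}[Proof of \eqref{eq:L3}]
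By Duhamel's formula, the left side is at most
\[
|t|\sup_{|s|\le|t|}\sum_y\big\|[h_y^e-h_y^\pm,\tau_s^\pm(a)]\big\|.
\]
Let $r=d(x,\partial\Omega)$. By Assumption \ref{a2}, the terms with $|y-x|<r/2$ add up to at most $C\br r^2e^{-\nu r/2}$. By \eqref{eq:commnorm} and \eqref{eq:L2}, each other term is at most $C_k\br t^{k+2}\br{x-y}^{-k-2}$. Summing over $y$ gives \eqref{eq:L3}.
\end{proof}

\begin{thebibliography}{LMTW24}

\bibitem[AMP18]{AMP18} G. Antinucci, V. Mastropietro and M. Porta, \emph{Universal edge transport in interacting Hall systems}, Comm. Math. Phys. \textbf{362} (2018), 295--359.

\bibitem[BBDF18]{BBDF18} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, \emph{Quantization of conductance in gapped interacting systems}, Ann. Henri Poincar\'e \textbf{19} (2018), 695--708.

\bibitem[BBDF20]{BBDF20} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, \emph{A many-body index for quantum charge transport}, Comm. Math. Phys. \textbf{375} (2020), 1249--1272.

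\bibitem[BHM10]{BHM10} S. Bravyi, M. B. Hastings and S. Michalakis, \emph{Topological quantum order: stability under local perturbations}, J. Math. Phys. \textbf{51} (2010), 093512.

\bibitem[BY26]{BY26} S. Becker and M. Yang, \emph{Don't mind the gap: absolutely continuous edge spectrum in a mobility gap}, arXiv:2609.25000.

\bibitem[C62]{C62} L. Carleson, \emph{Interpolations by bounded analytic functions and the corona problem}, Ann. of Math. \textbf{76} (1962), 547--559.

\bibitem[CMP24]{CMP24} F. Caragiulo, V. Mastropietro and M. Porta, \emph{Edge transport in Haldane-like models with quasi-periodic disorder}, arXiv:2410.03946.

\bibitem[DS19]{DS19} W. De Roeck and M. Salmhofer, \emph{Persistence of exponential decay and spectral gaps for interacting fermions}, Comm. Math. Phys. \textbf{365} (2019), 773--796.

\bibitem[DSZ24]{DSZ24} A. Drouot, J. Shapiro and X. Zhu, \emph{Absolutely continuous spectrum for truncated topological insulators}, arXiv:2410.02157.

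\bibitem[DSZ25]{DSZ25} A. Drouot, J. Shapiro and X. Zhu, \emph{Edge spectrum for truncated $\ZZ_2$-insulators}, arXiv:2501.13096.

\bibitem[DZ23]{DZ23} A. Drouot and X. Zhu, \emph{Topological edge spectrum along curved interfaces}, Int. Math. Res. Not. (2024); arXiv:2311.00918.

\bibitem[DZ24]{DZ24} A. Drouot and X. Zhu, \emph{The bulk-edge correspondence for curved interfaces}, arXiv:2408.07950.

\bibitem[F54]{F54} R. P. Feynman, \emph{Atomic theory of the two-fluid model of liquid helium}, Phys. Rev. \textbf{94} (1954), 262--277.

\bibitem[FK91]{FK91} J. Fr\"ohlich and T. Kerler, \emph{Universality in quantum Hall systems}, Nuclear Phys. B \textbf{354} (1991), 369--417.

\bibitem[GMP86]{GMP86} S. M. Girvin, A. H. MacDonald and P. M. Platzman, \emph{Magneto-roton theory of collective excitations in the fractional quantum Hall effect}, Phys. Rev. B \textbf{33} (1986), 2481--2494.

\bibitem[H04]{H04} M. B. Hastings, \emph{Lieb--Schultz--Mattis in higher dimensions}, Phys. Rev. B \textbf{69} (2004), 104431.

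\bibitem[H19]{H19} M. B. Hastings, \emph{The stability of free Fermi Hamiltonians}, J. Math. Phys. \textbf{60} (2019), 042201.

\bibitem[HM15]{HM15} M. B. Hastings and S. Michalakis, \emph{Quantization of Hall conductance for interacting electrons on a torus}, Comm. Math. Phys. \textbf{334} (2015), 433--471.

\bibitem[K06]{K06} A. Kitaev, \emph{Anyons in an exactly solved model and beyond}, Ann. Physics \textbf{321} (2006), 2--111.

\bibitem[KS20]{KS20} A. Kapustin and N. Sopenko, \emph{Hall conductance and the statistics of flux insertions in gapped interacting lattice systems}, J. Math. Phys. \textbf{61} (2020), 101901.

\bibitem[LMTW24]{LMTW24} J. Lampart, M. Moscolari, S. Teufel and T. Wessel, \emph{Equality of magnetization and edge current for interacting lattice fermions at positive temperature}, arXiv:2403.17566.

\bibitem[LSM61]{LSM61} E. Lieb, T. Schultz and D. Mattis, \emph{Two soluble models of an antiferromagnetic chain}, Ann. Physics \textbf{16} (1961), 407--466.

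\bibitem[MP22]{MP22} V. Mastropietro and M. Porta, \emph{Multi-channel Luttinger liquids at the edge of quantum Hall systems}, Comm. Math. Phys. \textbf{395} (2022), 1097--1173.

\bibitem[MZ13]{MZ13} S. Michalakis and J. P. Zwolak, \emph{Stability of frustration-free Hamiltonians}, Comm. Math. Phys. \textbf{322} (2013), 277--302.

\bibitem[NS66]{NS66} D. J. Newman and H. S. Shapiro, \emph{Certain Hilbert spaces of entire functions}, Bull. Amer. Math. Soc. \textbf{72} (1966), 971--977.

\bibitem[NSY18]{NSY18} B. Nachtergaele, R. Sims and A. Young, \emph{Lieb--Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems}, Contemp. Math. \textbf{717} (2018), 93--115.

\bibitem[S90]{S90} M. Stone, \emph{Schur functions, chiral bosons, and the quantum-Hall-effect edge states}, Phys. Rev. B \textbf{42} (1990), 8399--8404.

\bibitem[W90]{W90} X.-G. Wen, \emph{Chiral Luttinger liquid and the edge excitations in the fractional quantum Hall states}, Phys. Rev. B \textbf{41} (1990), 12838--12844.

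\end{thebibliography}
\end{document}
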